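# The Burbea branches end at vortex patches with right-angle corners

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $m\ge3$ we prove that the global branch of $m$-fold symmetric rotating vortex patches bifurcating from the disk accumulates, at its far end, only on patches with exactly $m$ corners of $90^\circ$. This proves the limiting-solutions conjecture of Hassainia, Masmoudi and Wheeler. The main step is a convexity property that persists along the branch: if the boundary is $r=R(\theta)$, then $R^{-m}$ is a strictly concave function of $\cos m\theta$. No computer assistance is used.

## 1. Introduction

A bounded simply connected domain $D\subset\mathbb C$ is a *V-state* with angular velocity $\Omega$ if
$$\Psi=\psi_D-\tfrac12\Omega|z|^2-\mathrm{const},\qquad \psi_D=\tfrac1{2\pi}\log|\cdot|*\mathbf 1_D,$$
vanishes on $\partial D$. The vorticity $\mathbf 1_D$ then rotates rigidly under the planar Euler equations.

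### Known results

Deem and Zabusky [DZ] computed $m$-fold V-states, and Burbea [B] constructed them near the disk (see also [HMV]). Wu, Overman and Zabusky [WOZ, O] found numerically that the branches with $m\ge3$ end at patches with $90^\circ$ corners. The strongest known result on the whole branch is the following.

**Theorem A** (Hassainia–Masmoudi–Wheeler [HMW, Theorem 1.1 and §§2–4]). *For $m\ge2$ there is a curve of V-states $D_s=\{r<R_s(\theta)\}$, $s\ge0$, with angular velocities $\Omega_s$. Each has logarithmic capacity one, and $R_s$ is analytic, even and $2\pi/m$-periodic. Moreover:*

1. *In the exterior conformal parametrisation the curve is continuous in $C^{3,\alpha}\times\mathbb R$. It starts at the unit disk as the real-analytic Crandall–Rabinowitz curve of the mode $\cos m\theta$.*
2. *For $s>0$, $R_s'<0$ on $(0,\pi/m)$ and $R_s''(0)<0<R_s''(\pi/m)$.*
3. *$\partial_r\Psi_s>0$ on $\partial D_s$, and $\min_{\partial D_s}\partial_r\Psi_s\to0$ as $s\to\infty$.*

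We also use that $0<\Omega<\frac12$ for every non-circular V-state with $C^1$ boundary [GPSY].

Conjecture 1.3 of [HMW] states that patches with $90^\circ$ corners arise as weak limits of $D_s$ as $s\to\infty$. Theorem A alone leaves other endings possible, such as a radial tangent, a cusp, or pinching at the origin. Three later results are closest to the conjecture.

- Park [P] bounded the amplitude along the branch for sufficiently large $m$.
- Wang, Zhang and Zhou [WZZ] showed that singular points of a Lipschitz V-state are right-angle corners.
- Huang, Tong and Zheng [HTZ] constructed V-states with $90^\circ$ corners for $m\ge12$ by a fixed-point method. Their patches are not known to be limits of the branch, and they list the conjecture as open.

### The new result

Define $\sigma_s$ on $[-1,1]$ by $\sigma_s(\cos m\theta)=R_s(\theta)^{-m}$.

**Theorem 1.** *Let $m\ge3$.*

1. *For every $s>0$, $\sigma_s''<0$ on $[-1,1]$.*
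2. *$\sup_s(\max R_s/\min R_s)<\infty$ and $\sup_s\Omega_s<\frac12$.*
3. *Every sequence $s_j\to\infty$ has a subsequence along which $R_{s_j}\to R$ uniformly, $\Omega_{s_j}\to\Omega\in(0,\frac12)$, and $\Psi_{s_j}\to\Psi$ in $C^1_{\rm loc}$. The limit $\{r<R(\theta)\}$ is a V-state, $R>0$, $R\in C^1([0,2\pi/m])$, and*
$$R'(0^\pm)=\mp R(0).$$
*Thus the limit has exactly $m$ corners, each of $90^\circ$. They are the only boundary points where $\nabla\Psi=0$.*
4. *For every $s>0$, the critical points of $\Psi_s$ outside $D_s$ are exactly $m$ nondegenerate saddles and $m$ nondegenerate centres. Adjacent saddles are joined by two streamlines, which enclose closed streamlines around one centre. A limit in (3) has exactly $m$ critical points outside its closure, all centres.*

Part (3) proves the conjecture for every $m\ge3$. For $3\le m\le11$, even the existence of V-states with corners is new. We do not prove that the limit is independent of the subsequence.

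Part (4) proves the persistence of cat's eyes, Conjecture 1.4 of [HMW], apart from its further assertion that all remaining streamlines are polar graphs.

### Method

The strategy comes from Mao and Wang [MW], who study gravity waves in an annulus. Their global curve, like that of Theorem A, initially gives only a vanishing azimuthal velocity somewhere. In log-polar variables they propagate an additional *curvature inequality* along the curve by excluding a first point of equality. Such inequalities bound the slope and force the degeneration to occur at the crest, where a blow-up identifies the corner.

Their first-contact argument uses Bernoulli's boundary condition, which a patch does not have. We use a different curvature inequality, part (1), and a nonlocal contact argument. In the variable $z^{m/2}$, the domains with affine $\sigma$ are Kirchhoff ellipses, and we compare the patch with the ellipse tangent at the contact point.

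## 2. Log-polar variables and the start of the branch

Put
$$\nu=\tfrac2m\le\tfrac23,\qquad \zeta=z^m=\rho e^{ix}=e^{y+ix},\qquad c=\cos x.$$
We keep the letter $D$ for the patch in these variables. Its boundary is $y=\eta(x):=m\log R(x/m)$, so that $\sigma(c)=e^{-\eta(x)}$. The *crest* is at $x=0$ and the *trough* at $x=\pi$.

Let $\Phi(x,y)=\frac1{2\pi}\log|1-e^{y+ix}|$. By the $m$-fold symmetry, $U:=m^2\Psi$ is
$$U=\int_{-\pi}^{\pi}\!\int_{-\infty}^{\eta(\tilde x)}\Phi(x-\tilde x,y-\tilde y)e^{\nu\tilde y}\,d\tilde y\,d\tilde x-\frac{2\Omega}{\nu^2}e^{\nu y}-k \tag{2.1}$$
for a constant $k$. Hence $\Delta U=e^{\nu y}(\mathbf 1_D-2\Omega)$, and $U<0$ in $D$ by the maximum principle for $\Psi$.

Write $\tilde\eta=\eta(\tilde x)$, and evaluate $\Phi$ at $(x-\tilde x,y-\tilde\eta)$. Differentiating (2.1) gives
$$U_x=\int_{-\pi}^\pi\Phi\,\tilde\eta'e^{\nu\tilde\eta}d\tilde x,\qquad U_y-\nu U=\nu k-\int_{-\pi}^\pi\Phi\, e^{\nu\tilde\eta}d\tilde x. \tag{2.2}$$
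Pair $\tilde x$ with $-\tilde x$ and use $\log(a/b)\ge(a-b)/a$. For $0\le x\le\pi$ this gives
$$U_x\ge\frac{\sin x}{2\pi}\int_0^\pi\frac{|\tilde\eta'|\sin\tilde x\;e^{\nu\tilde\eta}}{1+\cosh(y-\tilde\eta)}\,d\tilde x. \tag{2.3}$$

**Regularity.** The boundary values of $\nabla\psi_D$ are given by a Cauchy integral and are as regular as $R$ in each space $C^{j,\alpha}$, $j\ge1$ [HMW, §2]. Since $R'=-\Psi_\theta/\Psi_r$, induction bounds $R_s$ in every $C^j$, locally uniformly in $s\ge0$. By interpolation, $s\mapsto R_s$ is continuous in every $C^j$. An even periodic $C^{2j}$ function is a $C^j$ function of $\cos x$, with a corresponding norm bound. So $\sigma_s$ is smooth and depends continuously on $s$ in $C^2[-1,1]$. By Theorem A(2), $\sigma_s'<0$ on $[-1,1]$ for $s>0$.

**Lemma 2.** *For small $s>0$, $\sigma_s''<0$ on $[-1,1]$.*

*Proof.* Dilate so that $\eta$ has mean zero, and let $\varepsilon$ be its first cosine coefficient. By Theorem A(1), $\eta=\varepsilon\cos x+\varepsilon^2\eta_2+O(\varepsilon^3)$ in $C^1$, where $\eta_2$ has no modes $0$ and $1$. By (2.2), the boundary condition $U_x+\eta'U_y=0$ reads
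$$\nu k\,\eta'=\int_{-\pi}^\pi\Phi(x-\tilde x,\eta-\tilde\eta)(\eta'-\tilde\eta')e^{\nu\tilde\eta}d\tilde x.$$
The kernel equals $\Phi(x-\tilde x,0)+(\eta-\tilde\eta)/4\pi+O(\varepsilon^2)$ uniformly. The operator $T=-\Phi(\cdot,0)\,*$ annihilates constants and multiplies $e^{ijx}$ by $1/(2|j|)$. Therefore
$$(\nu k-T)\eta'=\nu T(\eta\eta')-\nu\eta'T\eta+\tfrac12\eta\eta'+O(\varepsilon^3)=-\tfrac{2-\nu}8\varepsilon^2\sin2x+O(\varepsilon^3).$$
It follows that $\nu k=\frac12+O(\varepsilon^2)$ and $\eta_2=\frac{2-\nu}4\cos2x$.

The remainder in the expansion of $\eta$ is bounded in every $C^j$, so it is $o(\varepsilon^2)$ in $C^4$ by interpolation. Expanding $e^{-\eta}$ gives $\sigma''=-(1-\nu)\varepsilon^2+o(\varepsilon^2)$ uniformly. ∎

## 3. An inequality on rays

This section is independent of the fluid problem. In §4, the function $H_\nu$ below will be the primitive of the contact kernel along a ray. There $\ell=1/\rho-1$, and the ray leaves the tangent ellipse at $\ell=L$.

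Fix $x_0\in[0,\pi]$, $x\in(0,\pi)\setminus\{x_0\}$ and $L\ne0$. Put $c_0=\cos x_0$ and $d=c-c_0$. For $\ell>-1$ define
$$A_\pm=1-e^{i(x\pm x_0)},\qquad n=(\ell+A_+)(\ell+A_-),$$
$$\mu=\frac{\ell^2}n,\qquad g=\frac{A_+A_-}n,\qquad \kappa=\frac{n'}n+\frac gL,\qquad w=(1+\ell)^{1-\nu},$$
$$H_\nu(\ell)=\operatorname{Re}\Big[-w\kappa+\frac1L\int_0^\ell w\kappa g\Big]. \tag{3.1}$$
The function $H_1$ is given by the same formula with $w=1$.

**Proposition 3.** *Let $0<\nu\le\frac23$. Then $H_\nu(\ell)<H_1(L)$ in each of the following cases:*

- **(T)** *(trough side) $d<0$ and $0<\ell\le L$;*
- **(C)** *(crest side) $d>0$ and $-d/(1-c_0)\le\ell\le L<0$.*

### 3.1. Identities and bounds

Put
$$e_\pm=\frac{\ell}{\ell+A_\pm},\quad p=|\mu|,\quad M=\operatorname{Re}\mu,\quad G=\operatorname{Re}g,\quad S=1+M-G,\quad f=\operatorname{Re}\big[(1-\mu)^2\big].$$
Then $\mu=e_+e_-$, $g=(1-e_+)(1-e_-)$, and $\ell n'/n=e_++e_-=1+\mu-g$. Differentiation verifies
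$$\kappa g=-g'+\frac{g^2}L,\qquad \int_0^\ell g^2=\int_0^\ell(1-\mu)^2+\ell(\mu+g-1). \tag{3.2}$$
Since $\operatorname{Re}\kappa=S/\ell+G/L$ and $g(0)=1$, we obtain
$$L^2H_1(\ell)=\int_0^\ell f-L-2M(L-\ell)-S\frac{(L-\ell)^2}\ell.$$
Thus, with $M$ and $S$ evaluated at $\ell$,
$$I:=L^2\big[H_1(L)-H_1(\ell)\big]=\int_\ell^Lf+2M(L-\ell)+S\frac{(L-\ell)^2}{\ell}. \tag{3.3}$$

**Bounds in case (T).** These use only $\ell>0$ and $\operatorname{Re}A_\pm\ge0$. We have $|e_\pm-\frac12|\le\frac12$, that is, $\cos\arg e_\pm\ge|e_\pm|$. Use $\cos(a+b)\ge2\cos a\cos b-1$ and $\mu+g=\frac12+2(e_+-\frac12)(e_--\frac12)$ to get
$$p\le1,\qquad |g|\le1,\qquad S\ge2p,\qquad M\ge2p^2-p,\qquad M+G\ge0. \tag{3.4}$$

**Bounds in case (C).** Let $\rho=e^y=1/(1+\ell)$ and $\zeta=\rho e^{ix}$. In both cases,
$$N:=\rho^2n=\zeta^2-2c_0\zeta+1=2\zeta J,\qquad J:=\cosh(y+ix)-c_0,$$
$$|J|^2=(\cosh y-1)^2+2(1-cc_0)(\cosh y-1)+d^2. \tag{3.5}$$
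Also $A_+A_-=2de^{ix}$, so that $g=\rho d/J$ and $\mu=(\rho-1)^2/N$.

In case (C) we have $\rho>1$, and the lower bound on $\ell$ says
$$(\rho-1)(1-c)\le d,\qquad\text{hence}\qquad c\rho-c_0\ge\rho-1\ge\sinh y. \tag{3.6}$$
Put $q=d/|J|$, and note that $p=(\cosh y-1)/|J|$. By (3.5), $p$ increases with $\rho$, and $p+q\le1$ because $1-cc_0\ge d$. By (3.6),
$$\operatorname{Re}N=(\rho-1)^2+2\rho\big[cd-(\rho-1)(1-c^2)\big]\ge(\rho-1)^2-2\rho d, \tag{3.7}$$
and $\operatorname{Re}J\ge(1-c)\sinh y\ge0$. Consequently, using $d\le2$,
$$M\ge p^2-pq\ge2p^2-p,\qquad 0\le G\le|g|\le\frac{\rho d}{\cosh y-1+d}\le\frac4{(2+\ell)^2}. \tag{3.8}$$

**Bounds in both cases.** We have $f=1-2M+2M^2-p^2$ and $M\ge2p^2-p\ge-\frac18$. If $M\ge0$, then $f\le1$. If $M<0$, then
$$f-1\le\tfrac94|M|-p^2\le\tfrac94p-\tfrac{11}2p^2<\tfrac14.$$
Hence
$$\tfrac12-p^2+2(\tfrac12-p)_+^2\le f\le\tfrac54,\qquad f>1\ \Longrightarrow\ M<-\tfrac49p^2. \tag{3.9}$$
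All these bounds also hold at every point between $0$ and $\ell$.

### 3.2. The trough side for $\nu=1$

**Lemma 4.** *In case (T), $I\ge0$.*

*Proof.* For fixed $\ell$ and $L$, the right side of (3.3) is the real part of a bounded holomorphic function of each $A_\pm$ in the right half-plane, continuous up to the boundary. By the minimum principle and continuity, we may assume $A_\pm=ia_\pm$ with real $a_\pm\ne0$. By homogeneity we may also take $\ell=1$.

We first claim that $\int_0^Lf\ge0$ for every $L>0$. At a point $t>0$,
$$|n|^2(1-\mu)=a_+^2a_-^2+(a_+^2+a_+a_-+a_-^2)t^2+i(a_++a_-)t^3.$$
So $f$ starts positive and changes sign at most once. By (3.2),
$$\int_0^\infty f=\int_0^\infty\operatorname{Re}(g^2)=\tfrac12a_+^2a_-^2\int_{\mathbb R}n^{-2}.$$
By residues, the last integral is $0$ if $a_+a_->0$, and is $4\pi|a_+-a_-|^{-3}$ otherwise. This proves the claim.

Now regard $I$ as a function of $L\ge1$, with $I(1)=0$. Write $p=p(1)$ and $b=a_+^2+a_-^2$. By (3.4) and (3.9),
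$$I'(L)\ge\tfrac12-p(L)^2+4p^2+(4L-6)p.$$
Directly from the definition of $p$,
$$p(L)\le L^2p,\qquad p(L)^2\le\frac{L^2}{L^2+b},\qquad p\ge\frac2{2+b}.$$

- If $1\le L\le\sqrt2$, then $I'\ge\frac12+(4-L^4)p^2+(4L-6)p$. This expression is concave in $L$ and positive at both endpoints.
- If $\sqrt2\le L\le7$, then $p(L)^2\le L^2p/2$ and $\frac12L^2-4L+6\le\frac52$. So $I'\ge\frac12+4p^2-\frac52p>0$.
- If $L\ge7$ and $I'(L)<0$, then $p(L)^2>\frac12$, so $b<L^2$. The claim and $f\le\frac54$ give
$$I(L)\ge-\tfrac54+2p(L-1)(L-2)\ge-\tfrac54+\frac{4(L-1)(L-2)}{2+L^2}>0.$$

Thus $I$ and $I'$ are never both negative. Since $I(1)=0$, it follows that $I\ge0$. ∎

### 3.3. The crest side for $\nu=1$

**Lemma 5.** *In case (C), $I\ge0$.*

*Proof.* Using $\operatorname{Im}J=\sinh y\sin x$ and $\partial_y|J|^2=2\sinh y\,(\cosh y-cc_0)$, one finds
$$\rho\operatorname{Re}(J^{-2})-\partial_y\frac{\sinh y}{|J|^2}=\frac{\sinh y\,\big[(c\rho-c_0)^2-\sinh^2y\big]}{|J|^4}.$$
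This is nonnegative by (3.6). Integrate from $0$ to $y$ and use $|\ell|=1-e^{-y}\le\sinh y$:
$$I_0:=\int_0^1\operatorname{Re}\big(g(t\ell)^2\big)dt=\frac{d^2}{|\ell|}\int_1^\rho\operatorname{Re}(J^{-2})\,d\rho\ge q^2.$$
Here and below, $p,q,M,S$ are evaluated at $\ell$.

Put $\gamma=L/\ell$, which we may assume is less than $1$, and let $\phi(t)=f(t\ell)+2M$. By (3.2), $S=\int_0^1\phi-I_0$. So (3.3) becomes
$$\frac I{|\ell|}=\gamma(2-\gamma)\int_\gamma^1\phi-(1-\gamma)^2\int_0^\gamma\phi+(1-\gamma)^2I_0.$$
Let $\bar f=\max_{[\ell,0]}f$ and $\phi_+=\bar f+2M$, so that $\phi\le\phi_+$. By (3.8), (3.9), the monotonicity of $p$, and $pq\le\frac14$,
$$\phi\ge\phi_-:=\tfrac12-p^2+2(\tfrac12-p)_+^2+2M\ge p^2.$$
Therefore
$$\begin{aligned}\frac{I}{|\ell|(1-\gamma)}&\ge\gamma^2\phi_-+(1-\gamma)^2q^2+\gamma(1-\gamma)(2\phi_--\phi_++q^2)\\&\ge\gamma(1-\gamma)\big(2pq+2\phi_--\phi_++q^2\big)\\&\ge\gamma(1-\gamma)\big(1+(1-2p)_+^2+q^2-\bar f\big).\end{aligned}$$
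This finishes the proof if $\bar f\le1$.

If $\bar f>1$, it suffices to show $q\ge\frac54p$. Indeed, then $p\le\frac49$ and $(1-2p)^2+q^2\ge\frac{25}{89}>\frac14$, whereas $\bar f\le\frac54$. Note that $q/p=2\rho d/(\rho-1)^2$.

- If $c\le\frac12$, then (3.6) gives $2d\ge\rho-1$ and $\rho\le4$. So $q/p\ge\frac43$.
- If $c>\frac12$, choose $\rho_1=1+t(\rho-1)$, $0<t\le1$, at which $f>1$. By (3.9), $\operatorname{Re}N<-\frac49(\rho_1-1)^2$ there. The identity in (3.7), together with (3.6), gives
$$\tfrac{13}9t^2(\rho-1)^2<2\rho d\,[(1+c)t-c]\le2\rho d\,\frac{(1+c)^2}{4c}t^2\le\tfrac98\cdot2\rho d\,t^2.$$
So $q/p>\frac{104}{81}>\frac54$. ∎

### 3.4. Changing the weight

**Lemma 6.** *Let $0<\nu\le\frac23$. Then $H_\nu(\ell)<H_1(\ell)$ in case (T), and $H_\nu(L)<H_1(L)$ in case (C). In both cases $H_1(L)-H_\nu(L)$ is bounded by an absolute constant.*

*Proof.* Let $\varphi=w-1$, so that $0<\varphi(\ell)/\ell\le1$. Let $\langle\cdot\rangle$ be the average over $t\in[0,1]$ for the probability measure with distribution function $\varphi(t\ell)/\varphi(\ell)$. A subscript $t$ means evaluation at $t\ell$.

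Put $\lambda=\ell/L$. Integrating by parts with (3.2) gives
$$H_1(\ell)-H_\nu(\ell)=\frac{\varphi(\ell)}\ell Q(\lambda),\qquad Q(\lambda)=S+\lambda\big(2G-\langle G_t\rangle\big)-\lambda^2B,$$
where $B=\big\langle\int_t^1\operatorname{Re}(g_\tau^2)\,d\tau\big\rangle$. Boundedness follows from $|\mu|\le1$ and $|g|\le4$. By (3.2), $M_t\ge-\frac18$ and $f\le\frac54$,
$$\begin{aligned}Q(1)&=\Big\langle(1-t)(1-G_t)+1+tM_t-\int_t^1f_\tau\,d\tau\Big\rangle\\&\ge\Big\langle(1-t)(1-G_t)+\tfrac98t-\tfrac14\Big\rangle.\end{aligned} \tag{3.10}$$

*Case (T).* The function $\varphi(\ell)/\ell^{1-\nu}$ is increasing. Hence $\varphi(t\ell)/\varphi(\ell)\le t^{1-\nu}\le t^{1/3}$, and so $\langle t\rangle\ge\frac14$. Since $G_t\le1$, we get $Q(1)\ge\frac1{32}$.

If $B\ge0$, then $Q$ is concave with $Q(0)=S\ge0$, so $Q>0$ on $(0,1]$. If $B<0$, then (3.4) gives $Q(\lambda)>(1-\lambda)S+\lambda(M+G)\ge0$.

*Case (C), with $\ell=L$.* By (3.8) and (3.10), $Q(1)\ge\langle\omega\rangle$, where
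$$\omega(t)=(1-t)\Big(1-\frac4{(2-t)^2}\Big)+\frac98t-\frac14.$$
This function is convex, $\omega(0)<0$, and $\int_0^1\omega=\frac{45}{16}-4\log2>0$. So it changes sign once, from negative to positive. The density of our measure is proportional to $(1+t\ell)^{-\nu}$, which increases in $t$ because $\ell<0$. Hence $\langle\omega\rangle>0$. ∎

*Proof of Proposition 3.* In case (T), Lemmas 6 and 4 give $H_\nu(\ell)<H_1(\ell)\le H_1(L)$.

In case (C), use $H_\nu'=wH_1'-w'\operatorname{Re}\kappa$ and integrate by parts:
$$H_\nu(L)-H_\nu(\ell)=w(\ell)\big[H_1(L)-H_1(\ell)\big]+\int_\ell^Lw'(t)\big[H_1(L)-H_1(t)-\operatorname{Re}\kappa(t)\big]dt.$$
For $\ell\le t\le L$, (3.8) gives $t\operatorname{Re}\kappa(t)=S+Gt/L\ge S+G=1+M>0$. So $\operatorname{Re}\kappa(t)<0$. Since $w'>0$, Lemma 5 shows that the right side is nonnegative. Lemma 6 now gives $H_\nu(\ell)\le H_\nu(L)<H_1(L)$. ∎

## 4. Concavity persists: proof of Theorem 1(1)

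Suppose that part (1) fails. By Lemma 2 and continuity, there is a first $s>0$ at which $\sigma=\sigma_s$ is concave and $\sigma''(c_0)=0$ for some $c_0=\cos x_0\in[-1,1]$.

Dilate so that $\sigma(c_0)=1$, and put $\beta=-1/\sigma'(c_0)>0$ and $\alpha=c_0+\beta$. The tangent line at $c_0$ satisfies
$$\sigma_E(c):=\frac{\alpha-c}\beta\ge\sigma(c)>0\quad\text{on }[-1,1].$$
Hence $\alpha>1$, and $E=\{\rho<1/\sigma_E(c)\}$ is contained in $D$. The radial thickness of $D\setminus E$ is $O(|c-c_0|^3)$.

Let $P_t$ be the point of $\partial E$ with modulus $t$ in the closed upper $\zeta$-half-plane. Then $\operatorname{Re}P_t=\alpha t-\beta$, and $P_1=e^{ix_0}$ is the contact point. Put
$$N(t,\zeta)=(\zeta-P_t)(\zeta-\bar P_t)=\zeta^2-2(\alpha t-\beta)\zeta+t^2.$$
For a set $X$ symmetric about the real axis, define
$$V_X^\nu(t)=\int_0^\pi\!\!\int_{\rho e^{ix}\in X}\log|N(t,\zeta)|\,\rho^{\nu-1}d\rho\,dx,\qquad \mathcal L_\nu V=V''(1)+(1-\nu)V'(1).$$
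The derivatives are understood as those of a second-order Taylor expansion at $t=1$, one-sided if $c_0=\pm1$.

**Step 1: two vanishing quantities.** Since $U$ is Lipschitz and vanishes on $\partial D$, we have $U(P_t)=O(|t-1|^3)$. By (2.1), $V_D^\nu(t)=C_1+C_2t^\nu+O(|t-1|^3)$. Thus
$$\mathcal L_\nu V_D^\nu=0. \tag{4.1}$$

Next, $\{X_1+iX_2:(X_1+iX_2)^2\in E\}$ is the ellipse $(\alpha-1)X_1^2+(\alpha+1)X_2^2<\beta$. Up to constants, $V_E^1$ is the boundary value of its Newtonian potential. Classically, this potential is an affine function of $X_1^2$ and $X_2^2$ in the ellipse. On the boundary both are affine in $t$. Hence
$$\mathcal L_1V_E^1=0. \tag{4.2}$$

**Step 2: the kernel.** At $t=1$ let
$$K_1=\partial_t\log N=\frac{2(1-\alpha\zeta)}N,\qquad K_2=\partial_t^2\log N=\frac2N-K_1^2.$$
On the ray with angle $x$, use the notation of §3 with
$$\ell=1/\rho-1,\qquad L=\sigma_E(c)-1=-d/\beta.$$
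Since $A_+A_-/L=-2\beta e^{ix}$, we have $\rho K_1=\kappa$ and $\rho^2K_2=2/n-\kappa^2=\kappa'-\kappa g/L$. With $d\rho=-\rho^2d\ell$, this gives
$$\operatorname{Re}\big[K_2+(1-\nu)K_1\big]\rho^{\nu-1}d\rho=dH_\nu(\ell). \tag{4.3}$$

**Step 3: the contribution of $E$.** We claim that
$$\mathcal L_\nu V_E^\nu=\int_0^\pi\big[H_\nu(L)-H_1(L)\big]dx. \tag{4.4}$$

First let $|c_0|<1$. The density $(\rho^{\nu-1}-1)\mathbf 1_E$ of $V_E^\nu-V_E^1$ is $O(|\zeta-P_1|)$ near $P_1$. So its second derivative at $t=1$ can be taken under the integral, and the resulting integral converges absolutely. By (4.2),
$$\mathcal L_\nu V_E^\nu=\int_0^\pi\!\!\int_0^{1/\sigma_E}\operatorname{Re}\big[(K_2+(1-\nu)K_1)\rho^{\nu-1}-K_2\big]d\rho\,dx.$$
The kernels are holomorphic in $|\zeta|<1$, with $K_1(0)=2$ and $K_2(0)=-2$. By the mean value property, the same integrand has integral $\pi\int_0^1(2-2\nu\rho^{\nu-1})d\rho=0$ over $0<\rho<1$. We may therefore start the inner integral at $\rho=1$. Now (4.3) and $H_\nu(0)=H_1(0)$ give (4.4).

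For $c_0=\pm1$, keep $\alpha$ fixed and pass to the limit in $c_0$. The potential of a smooth domain is smooth along its boundary, and here it is even in the angle. So $V_E^\nu$ is smooth in $t$ up to the endpoints, and the left side of (4.4) converges. The right side converges by dominated convergence, using the bound in Lemma 6.

**Step 4: the contribution of $D\setminus E$.** Factor $N(t,\zeta)=(t-t_1)(t-t_2)$. On $D\setminus E$ the roots are bounded, and $|N(1,\zeta)|\ge2\rho|d|$ by (3.5). So $|1-t_j|\ge|d|/C$.

Put $\tau=|t-1|$, and recall that the radial thickness is $O(|d|^3)$.

- Where $|d|\ge2C\tau$, the second-order Taylor remainder of $\log|N|$ is $O(\tau^3/|d|^3)$. Its integral is $O(\tau^3)$.
- The rest of $D\setminus E$ has area $O(\tau^3)$. There the linear and quadratic Taylor terms integrate to $O(\tau^3)$. The logarithms integrate to $o(\tau^2)$ by Hölder's inequality.

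So we may differentiate under the integral. With $\ell_D=\sigma(c)-1$, (4.3) gives
$$\mathcal L_\nu V^\nu_{D\setminus E}=\int_0^\pi\big[H_\nu(\ell_D)-H_\nu(L)\big]dx. \tag{4.5}$$

**Step 5: the contradiction.** Adding (4.4) and (4.5),
$$\mathcal L_\nu V_D^\nu=\int_0^\pi\big[H_\nu(\ell_D)-H_1(L)\big]dx.$$
If $c<c_0$, then $0<\ell_D\le L$, which is case (T). If $c>c_0$, then $\ell_D\le L<0$. Moreover, concavity and $\sigma(1)>0$ give $\sigma(c)\ge(1-c)/(1-c_0)$, so this is case (C).

By Proposition 3 the integrand is negative almost everywhere. This contradicts (4.1). ∎

## 5. Uniform bounds: proof of Theorem 1(2)

Dilate so that $\min R=1$, and let $b=\max R$. Concavity and positivity give $\sigma(c)\ge(1-c)/2$ and $-\sigma'(c)\le\sigma(c)/(1-c)$. Hence
$$D\subset\Sigma:=\{r^m\sin^2(m\theta/2)\le1\},\qquad |\eta'(x)|\le\cot(x/2)\quad(0<x\le\pi). \tag{5.1}$$

**The amplitude.** Since $m>2$, the constant $K=\frac1{2\pi}\int_\Sigma|\xi|^{-1}dA(\xi)$ is finite. The subharmonic function
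$$v(z)=\psi_D(z)-\psi_D(0)=\frac1{2\pi}\int_D\log|1-z/\xi|\,dA(\xi)$$
satisfies $v\le K|z|$.

Write $\Psi=v-\frac12\Omega r^2-k_0$, where $k_0=-\Psi(0)>0$. Evaluating at a trough gives $k_0\le K$. Evaluating at a crest gives $\Omega/2\le K/b$. Since $\Psi\le0$ in $D$, it follows that $v\le2K$ on the crest rays for $r\le\sqrt b$.

Apply the maximum principle in the sector $0<\theta<2\pi/m$, $r<\sqrt b$. Since $\cos(5\pi/12)>\frac14$,
$$v\le2K+4Kb^{-1/8}r^{5/4}\cos\big(\tfrac54(\theta-\pi/m)\big).$$
By (2.3), $v$ attains its maximum over each circle $|z|=r$ on the trough ray. Its circular mean is at least $\frac12\log r$ for $r\ge1$, because $D$ contains the unit disk. Taking $r=b^{1/10}$ gives $\log b\le120K$.

The capacity lies between $\min R$ and $\max R$. So our normalisation differs from that of Theorem A by a factor bounded above and below.

**The angular velocity.** We now have $0\le\eta\le\eta_*$, with $\eta_*$ independent of $s$. Put
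$$a=\int_0^\pi|\eta'|\sin x\,dx=\int_0^\pi\eta\cos x\,dx.$$
By (2.3) there is $\delta_0>0$, independent of $s$, such that
$$U_x\ge\delta_0a\sin x\qquad(0\le x\le\pi,\ |y|\le\eta_*+1). \tag{5.2}$$
On the boundary, $U_y=U_x/|\eta'|$ for $0<x<\pi$. So (5.1) gives
$$U_y\ge\delta_0a(1-\cos x)\quad\text{on }\partial D. \tag{5.3}$$
By the divergence theorem, (5.2) and the Cauchy–Schwarz inequality,
$$\frac{1-2\Omega}\nu\int_0^\pi e^{\nu\eta}dx=\int_0^\pi U_y(1+\eta'^2)\,dx\ge\delta_0a\int_0^\pi\frac{\sin x}{|\eta'|}dx\ge4\delta_0.$$
Hence $1-2\Omega$ is bounded away from zero. ∎

## 6. The limit: proof of Theorem 1(3)

**Convergence.** Let $s_j\to\infty$, and keep the normalisation of §5. After passing to a subsequence, the dilation factors converge, $\Omega_j\to\Omega\in[0,\frac12)$, and $\eta_j(0)\to y_1$. By (5.1) we may also assume $\eta_j\to\eta$ locally uniformly on $(0,\pi]$.

The functions $\mathbf 1_{D_j}$ have uniformly bounded supports and converge almost everywhere. So $\Psi_j\to\Psi$ in $C^1_{\rm loc}$.

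Put $\eta(0)=\eta(0^+)$. If $\eta(0)<y_1$, then $\Psi$ vanishes on a segment of the crest ray outside $\overline D$. By analyticity it vanishes on the whole exterior ray. This is impossible, because $\psi_D\sim\frac{|D|}{2\pi}\log r$. Hence $\eta(0)=y_1$. Monotonicity now gives $\eta_j\to\eta$ uniformly, and $D$ is a V-state.

**Stagnation occurs at the crest.** By Theorem A(3), $\Psi_r$ vanishes somewhere on $\partial D$. So $D$ is not the unit disk, where $\Psi_r=\frac12-\Omega>0$ on the boundary. Hence $\eta$ is nonconstant and $a>0$.

The bounds (5.2) and (5.3) pass to the limit. By the implicit function theorem, $\eta$ is $C^1$ on $(0,2\pi)$. The zero of $\Psi_r$ must be at the crest, where $\nabla\Psi=0$ by symmetry. At a farthest point of $D$ we have $\partial_r\psi_D>0$, so $\Omega>0$.

**Expansion at the crest.** We use the logarithmic expansion familiar from work on cross singularities [O, ASW, WZZ]. We give the argument, since the limit is not yet known to be Lipschitz.

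Dilate so that $\eta(0)=0$, and put $Z=x+iy$. Near $Z=0$ we have $\Delta U=\mathbf 1_D-2\Omega+O(|Z|)$, and $U(0)=|\nabla U(0)|=0$.

By monotonicity of $\eta$, for $0<\delta<1$ the set $D\cap\{|Z|=\delta\}$ is an arc centred on the downward direction. Let $\vartheta(\delta)\in(0,\pi/2]$ be its half-angle, and put
$$\Lambda(\delta)=-\frac1{2\pi}\int_{D\cap\{\delta<|\xi|<1\}}\frac{dA(\xi)}{\xi^2}=\frac1{2\pi}\int_\delta^1\sin2\vartheta(t)\,\frac{dt}t.$$
This function is nondecreasing as $\delta\downarrow0$.

Up to a holomorphic function, $U_x-iU_y$ equals $\frac1{2\pi}\int_{|\xi|<1}\Delta U(\xi)(Z-\xi)^{-1}dA$. Subtract the value at $Z=0$. The region $|\xi|<2|Z|$ contributes $O(|Z|)$, and elsewhere
$$\frac1{Z-\xi}+\frac1\xi=-\frac Z{\xi^2}+O\Big(\frac{|Z|^2}{|\xi|^3}\Big).$$
This gives the first formula below. The second follows by radial integration, since $0\le\Lambda(t\delta)-\Lambda(\delta)\le\log(1/t)$ for $0<t\le1$:
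$$U_x-iU_y=\Lambda(|Z|)Z+O(|Z|),\qquad U=\tfrac12\Lambda(|Z|)(x^2-y^2)+O(|Z|^2). \tag{6.1}$$

**$\Lambda$ is unbounded.** Suppose it is bounded. Then there are $\delta_j\to0$ with $\vartheta(\delta_j)\to0$ or $\vartheta(\delta_j)\to\pi/2$. By (6.1) and elliptic estimates, a subsequence of $\delta_j^{-2}U(\delta_j\,\cdot)$ converges in $C^1$ on the closed unit disk. The limit $U_0$ satisfies $U_0(0)=|\nabla U_0(0)|=0$.

- If $\vartheta(\delta_j)\to\pi/2$, monotonicity shows that the rescaled patches fill the lower half-disk. There $U_0\le0$ and $\Delta U_0=1-2\Omega>0$. Hopf's lemma contradicts $\nabla U_0(0)=0$.
- If $\vartheta(\delta_j)\to0$, then inside the unit disk the rescaled patches and their boundaries collapse to the segment $\{0\}\times[-1,0]$. So $\Delta U_0=-2\Omega$ in the disk, and $U_0=0$ on the segment. Hence $\partial_x^2U_0=-2\Omega<0$ there. But $U_0$ is even in $x$, and nondecreasing in $x>0$ by (5.2). This is a contradiction.

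**The corner.** We have shown that $\Lambda(\delta)\to\infty$. On $\partial D$, the second formula in (6.1) gives $-y/x\to1$ as $x\downarrow0$. The first then gives
$$R'/R=\eta'=-U_x/U_y\to-1.$$
By symmetry, $R\in C^1([0,2\pi/m])$ and $R'(0^\pm)=\mp R(0)$. ∎

## 7. Cat's eyes: proof of Theorem 1(4)

Let $D$ be either $D_s$ with $s>0$ or a limit from §6, normalised by $\min R=1$. By (2.3), $U_x$ is bounded below by a positive multiple of $\sin x$ on $[0,\pi]$, locally uniformly in $y$. So exterior critical points lie on the crest and trough rays. Outside $\overline D$, $U_{xx}>0$ on the crest ray and $U_{xx}<0$ on the trough ray.

Write $\tilde\zeta=e^{\tilde\eta+i\tilde x}$. By (2.2),
$$e^{\nu y}\partial_y(e^{-\nu y}U_y)=-\frac1{2\pi}\int_{-\pi}^\pi\operatorname{Re}\frac{\zeta}{\zeta-\tilde\zeta}\;e^{\nu\tilde\eta}d\tilde x.$$
On the exterior crest ray, $\zeta>|\tilde\zeta|$. On the exterior trough ray, $\zeta<-1\le\operatorname{Re}\tilde\zeta$ by (5.1). In both cases the integrand is positive.

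Hence $e^{-\nu y}U_y$ has negative derivative on both exterior rays, and it tends to $-2\Omega/\nu<0$. It starts positive, except at a corner, where it starts at zero. So each exterior ray carries exactly one critical point, except that a ray from a corner carries none. At these points $U_{yy}<0$ and $U_{xy}=0$. They are therefore nondegenerate saddles on the crest rays and nondegenerate centres on the trough rays.

Finally, let $D=D_s$, and let $U_*>0$ be the saddle value. It is the strict global maximum of $U(0,\cdot)$. The set $\{y:U(\pi,y)\ge U_*\}$ is a compact interval containing the height of the saddle in its interior.

Since $U$ increases strictly in $x\in[0,\pi]$, the level set $\{U=U_*\}$ in this half-period consists of two arcs from the saddle to the trough ray. Each level strictly between $U_*$ and the centre value is a single arc with both ends on the trough ray. Reflection across that ray gives the two connecting streamlines and the closed streamlines between them. ∎
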